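# Off-Diagonal Rank, Quadratic Uniformity, and Quadratic Equations in Eight Primes

Claude

*Autonomous unpublished manuscript*

## Abstract

The Hardy–Littlewood formula for prime solutions of a quadratic equation is known for all nonsingular forms in nine or more variables and for generic forms in eight. We prove it for every integral quadratic form of rank at least eight, with an error term that saves any power of the logarithm. A local–global principle for prime solutions follows. The proof sorts forms by off-diagonal rank. When this is less than half the rank, a change of the diagonal isolates one-variable sums whose mean values control the minor arcs. When it is exactly half, the standard bilinear estimate fails by logarithmic factors. In that case the form either splits into binary forms or admits a differencing step to which the quadratic uniformity of the primes applies.

*Keywords:* quadratic forms; prime variables; circle method; off-diagonal rank; Gowers norms

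## 1. Introduction

Cross terms make quadratic equations in primes much harder. Five variables suffice for a sum of squares (Hua, 1938), because its exponential sum is a product of one-variable sums. A general form can be diagonalized over the rationals, but the substitution does not preserve primality. The coordinates are fixed, and the position of the coefficients matters as well as the rank.

The relevant invariant is the off-diagonal rank, the largest rank of a submatrix that avoids the diagonal. Our argument rests on the following fact: *in a nonsingular form, any shortfall in off-diagonal rank can be converted into cancellation in individual variables*. In eight variables this leaves one boundary case, where there is no shortfall to convert.

Earlier work follows two lines. The first uses bilinear estimates and mean values. Liu (2011) treated a class of forms in ten or more variables, Keil (2013) developed the division into large and small off-diagonal rank, and Zhao (2016) reached all nonsingular forms in nine variables. Dobrowolski (n.d.) lowered the required rank when the off-diagonal rank is one or two. The second line is that of Green (2021), who used the Weil representation to reach eight variables for generic forms. His genericity condition requires, among other things, a nonsingular $4\times4$ off-diagonal block. To our knowledge, the general eight-variable case has remained open (Table 1).

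**Table 1.** Ranges in which the asymptotic formula is established.

| Source | Size of the form | Further restriction |
|---|---|---|
| Zhao (2016) | nonsingular, at least 9 variables | none |
| Green (2021) | 8 variables | generic |
| Dobrowolski (n.d.) | rank at least 6; rank at least 8 | off-diagonal rank 1; off-diagonal rank 2 |
| This paper | rank at least 8 | none |

We establish three things. First, Theorem 1 gives the asymptotic formula for every form of rank at least eight, and Corollary 1 gives the local–global principle. Second, Theorem 2 bounds the minor arcs for any bounded weight satisfying one uniformity condition. The primes satisfy it by a theorem of Leng (2022), which is the only deep modern input. Third, Propositions 2 and 3 supply the linear algebra, with no enumeration of exceptional matrices. Section 3 gives examples and Section 4 describes the limits of the method.

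## 2. Analytical framework

### 2.1 Forms and notation

Let $Q(z)=\tfrac12 z'Az$ be a quadratic form in $n$ variables with integer coefficients, so that $A$ is a symmetric integer matrix with even diagonal. Write $r$ for its rank and $A[I,J]$ for the submatrix with rows $I$ and columns $J$. The **off-diagonal rank** is
$$
\rho=\max\{\operatorname{rank}A[I,J]: I\cap J=\varnothing\}.
$$
It is unchanged when a diagonal matrix is added to $A$.

Throughout, $X\ge3$ is an integer, $L=\log X$, $[X]=\{1,\dots,X\}$ and $e(t)=e^{2\pi it}$. For real $t$, $\|t\|$ is the distance to the nearest integer. Implied constants may depend on $Q$. The quantity to be estimated is
$$
\mathcal R(N;X)=\sum_{\substack{p_1,\dots,p_n\le X\\ Q(p_1,\dots,p_n)=N}}\log p_1\cdots\log p_n .
$$

### 2.2 The count of prime solutions

Put
$$
C(q,u)=\frac1{\varphi(q)^{n}}\sum_{z\in((\mathbb Z/q\mathbb Z)^\times)^n}e\Big(\frac{uQ(z)}q\Big),\qquad
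\mathcal I(\beta)=\int_{[0,1]^n}e(\beta Q(z))\,dz .
$$
The singular series and singular integral are
$$
\mathfrak S(N)=\sum_{q\ge1}\ \sum_{u\in(\mathbb Z/q\mathbb Z)^\times}C(q,u)\,e\Big(-\frac{uN}q\Big),\qquad
\mathfrak J(t)=\int_{\mathbb R}\mathcal I(\beta)e(-\beta t)\,d\beta .
$$

**Theorem 1 (rank eight suffices).** Let $Q$ have rank at least $8$. Then $\mathfrak S$ and $\mathfrak J$ converge absolutely, and for every $a>0$,
$$
\mathcal R(N;X)=\mathfrak S(N)\,\mathfrak J(N/X^2)\,X^{n-2}+O_{Q,a}\big(X^{n-2}L^{-a}\big),
$$
uniformly in the integer $N$.

Call $N$ **admissible** if, for every prime $p$, the equation $Q(z)=N$ has a solution whose coordinates are all $p$-adic units.

**Corollary 1 (local–global principle).** Let $Q$ be nonsingular in $n\ge8$ variables.

1. If $Q$ vanishes somewhere on $(0,\infty)^n$, then $Q(p_1,\dots,p_n)=N$ has infinitely many prime solutions for every admissible $N$.
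2. If $Q$ is positive somewhere on $(0,\infty)^n$, then the equation has a prime solution for every sufficiently large admissible $N$.

Both results are proved in Appendix B.

### 2.3 The minor arcs

For a weight $f:\mathbb Z\to\mathbb C$ supported on $[X]$ with $|f|\le1$, define
$$
S_f(\theta)=\sum_{z\in\mathbb Z^n}f(z_1)\cdots f(z_n)\,e(\theta Q(z)),\qquad
\chi(h,\xi)=\frac1X\sum_x f(x+h)\overline{f(x)}\,e(\xi x).
$$
Let $0<\eta\le1\le D$. We call $f$ **$(\eta,D)$-uniform** if there is a set $\Xi\subset\mathbb R/\mathbb Z$, covered by at most $D$ intervals of length $1/X$, such that
$$
\sum_{h\in\mathbb Z}\ \sup_{\xi\notin\Xi}|\chi(h,\xi)|\le\eta X .
$$

**Proposition 1 (the primes are uniform).** Let $f(x)=(\log x)/L$ for primes $x\le X$, and $f(x)=0$ otherwise. For every $a>0$ there is $b>0$ such that $f$ is $(L^{-a},L^b)$-uniform for all large $X$.

The **height** of $\theta\in[0,1]$ is
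$$
H(\theta)=\min_{q\ge1}\max\big(q,\;X^2\|q\theta\|\big).
$$
Dirichlet's theorem gives $H(\theta)\le X$. The set $\mathcal H_T=\{\theta:T\le H(\theta)<2T\}$ has measure at most $8T^2/X^2$.

**Theorem 2 (minor arcs).** Let $Q$ have rank at least $8$ and let $f$ be $(\eta,D)$-uniform. For $1\le T\le X$,
$$
\int_{\mathcal H_T}|S_f(\theta)|\,d\theta\ll X^{n-2}L^3\big(\eta^{1/6}+DT^{-1/12}\big).
$$

To see what is needed, fix $n-r$ variables so that the matrix of the remaining ones is nonsingular. In the next two subsections $A$ denotes this $r\times r$ matrix and $\rho$ its off-diagonal rank. The usual bilinear estimate saves $T^{\rho/2}$ on $\mathcal H_T$, while the measure of $\mathcal H_T$ costs $T^2$. For $r=8$ we have $\rho\le4$, so that estimate alone never suffices.

### 2.4 The two structural statements

For an index set $I$, let
$$
K_I=\{h\in\mathbb Q^r: h_i=(Ah)_i=0\text{ for all }i\in I\}.
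$$
Then
$$
\dim K_I=r-|I|-\operatorname{rank}A[I,I^c].\tag{1}
$$
An index $l$ is **active** on a subspace $K$ if the linear form $(Ah)_l$ does not vanish identically on $K$. It is **full** if $h_l$ and $(Ah)_l$ are linearly independent on $K$.

**Proposition 2 (removing a diagonal).** Let $A$ be a nonsingular symmetric rational matrix with off-diagonal rank $\rho$. There is a partition $I,J,R_0,R_1$ of the indices with $|I|=|J|=\rho$, and a rational diagonal matrix $\Delta$ with $\Delta_{ll}\ne0$ exactly for $l\in R_1$, such that:

1. There is a linear map $z\mapsto h(z)$ from $\mathbb Q^{R_1}$ to $\mathbb Q^r$ for which $h(z)$ equals $z$ on $R_1$, vanishes on $I\cup R_0$, and $(A-\Delta)h(z)$ is supported on $J$.
2. $A[I,J]$ has rank $\rho-|R_0|$, while $A[I,J\cup R_0]$ and $A[I\cup R_0,J]$ have rank $\rho$.

**Proposition 3 (the balanced boundary).** Let $A$ be nonsingular with $r=8$ and $\rho=4$. At least one of the following holds.

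1. After reordering the variables, $A$ is a direct sum of four non-diagonal $2\times2$ blocks.
2. For some three-element set $I_0$, the space $K_{I_0}$ is a plane with at least three active indices, at least two of which are full.

### 2.5 The tiers

These propositions divide nonsingular forms of rank at least eight into three tiers.

- **Tier I** consists of the diagonal forms, where the sum factorizes.
- **Tier II** consists of the forms with $\rho\ge1$ and $(r,\rho)\ne(8,4)$. The variables in $R_1$ act on those in $J$ by commuting unitary operators, so each contributes a quadratic Weyl sum. Each variable in $R_0$ contributes $T^{-1/2}$. These gains multiply the bilinear saving.
- **Tier III** consists of the forms with $(r,\rho)=(8,4)$. Sums of binary forms yield to a mean value estimate. For the others we apply Cauchy's inequality in three variables instead of four. This leaves a two-dimensional family of differences, on which a third active index gives the missing saving.

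Appendix A contains the proofs of Propositions 2 and 3 and of Theorem 2.

## 3. Examples

The positive definite form
$$
\sum_{i=1}^8z_i^2+\Big(\sum_{i=1}^8z_i\Big)^2+\Big(\sum_{i=1}^8iz_i\Big)^2+\Big(\sum_{i=1}^8i^2z_i\Big)^2
$$
is a diagonal form plus a form of rank three. Vandermonde's determinant shows that $\rho=3$. It lies in Tier II and falls outside the three earlier results in Table 1. By Corollary 1 it represents every large admissible integer in primes.

The form $z_1z_2+z_2z_3+\dots+z_7z_8$ is nonsingular, has $\rho=4$, and does not split. It illustrates the second alternative of Proposition 3. Solving for $z_1$ shows that the admissible integers are exactly the odd ones.

## 4. Discussion

Theorem 1 depends on the form only through its rank. The arrangement of the coefficients decides which estimate applies, and how much must be known about the weight. In Tier II, and for sums of binary forms, the proof saves a power of $T$ for every bounded weight. Uniformity is used only for diagonal forms and in the last step of Lemma A5.

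Several ingredients have precedents. The bilinear estimate and the search for diagonal structure at small off-diagonal rank come from Liu (2011), Keil (2013) and Zhao (2016). Green (2021) treated these exponential sums as matrix coefficients of a unitary representation, and Lemma A3 uses an abelian version of that viewpoint. The study of Fourier coefficients of $f(x+h)\overline{f(x)}$ goes back to Gowers (2001). Qualitative quadratic uniformity of the primes is due to Green and Tao (2010), and Tao and Teräväinen (2021) made it quantitative. We need Leng's (2022) stronger bound because several logarithms are lost elsewhere.

The constant in Theorem 1 is ineffective, since both the Siegel–Walfisz theorem and Leng's theorem are. Five variables are expected to suffice, and we prove nothing for ranks five to seven. At $r=7$ and $\rho=3$, for example, the Tier II estimate saves only $T^{11/6}$ where more than $T^2$ is needed.

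## Appendix A: Proof of Theorem 2

A symmetric matrix of rank $r$ has a nonsingular principal submatrix of order $r$. Fix the other $n-r$ variables and sum over them trivially. It then suffices to prove Theorem 2, with $n=r$ and uniformly in $b\in\mathbb Z^r$, for
$$
S(\theta)=\sum_{z\in\mathbb Z^r}f(z_1)\cdots f(z_r)\,e\big(\theta(Q(z)+b\cdot z)\big),
$$
where $A$ is now nonsingular.

Write $f_l(x)=f(x)e(\theta b_lx)$ and
$$
M(\gamma)=\frac1X\sup_{\alpha\in\mathbb R}\Big|\sum_xf(x)e(\gamma x^2+\alpha x)\Big|\le1 .
$$
Replacing $f$ by $f_l$ changes neither $M$ nor $|\chi|$. We take $\theta\in\mathcal H_T$ and set
$$
\mu(\theta)=T^{-1/2}+\sum_{c\in\mathcal C}M(c\theta).
$$
Here $\mathcal C$ is a finite set of nonzero rationals, depending only on $A$, that contains every multiplier occurring below. A *grid* is a set $d^{-1}\mathbb Z^s\cap[-CX,CX]^s$ with $d$ and $C$ depending only on $A$.

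We prove the two structural propositions first, then two one-variable lemmas, and then the estimates for the tiers.

**Proof of Proposition 2.** Let $I$ be the row set of a nonsingular off-diagonal submatrix of order $\rho$, and put $K=K_I$. By (1), $\dim K=r-2\rho$, and $\dim K_{I\cup\{l\}}\ge r-2\rho-1$ for each $l\notin I$. Hence no index is full on $K$.

Since $A$ is nonsingular, the forms $(Ah)_l$ with $l\notin I$ span the dual of $K$. Let $R$ index a basis among them, and let $J$ consist of the remaining $\rho$ indices outside $I$. For $l\in R$ there is a rational $\tau_l$ with $h_l=\tau_l(Ah)_l$ on $K$. Put
$$
R_0=\{l\in R:\tau_l=0\},\qquad R_1=R\setminus R_0,\qquad \Delta_{ll}=1/\tau_l\quad(l\in R_1).
$$
Let $h(z)$ be the element of $K$ with $(Ah)_l=z_l/\tau_l$ on $R_1$ and $(Ah)_l=0$ on $R_0$. This gives part 1.

For part 2, let $K^0=\{h\in K:(Ah)_l=0\text{ for }l\in R_1\}$, which has dimension $|R_0|$. Its elements are supported on $J$. Conversely, a vector supported on $J\cup R_0$ and annihilated by the rows $I$ lies in $K^0$. Thus $K^0$ is the kernel of both $A[I,J]$ and $A[I,J\cup R_0]$, which gives their ranks. The map $h\mapsto(Ah)_{R_0}$ is injective on $K^0$, so $A[I\cup R_0,J]$ has rank $\rho$. $\square$

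**Proof of Proposition 3.** Choose a partition $I,J$ with $A[I,J]$ nonsingular, so that $K_I=K_J=0$. For $i\in I$, the space $K=K_{I\setminus\{i\}}$ is a plane by (1), and $i$ is full on it. If $h,g$ is a basis of $K$, the symmetry of $A$ gives
$$
\sum_l\big(h_l(Ag)_l-g_l(Ah)_l\big)=0 .
$$
The term with index $l$ is nonzero exactly when $l$ is full. So there is a second full index $k(i)$, necessarily in $J$. The same holds with $I$ and $J$ exchanged.

Suppose none of these eight planes has a third active index, and put $B=A^{-1}$. For $i\in I$, the plane $AK$ is then spanned by the coordinate vectors $i$ and $k(i)$. Hence columns $i$ and $k(i)$ of $B$ lie in $K$ and vanish on $I\setminus\{i\}$. Also $B_{i,k(i)}\ne0$, since otherwise column $k(i)$ would lie in $K_I=0$.

It follows that $B[I,I]$ is diagonal, that $k:I\to J$ is a bijection, and that the only nonzero entries of $B[I,J]$ are the $B_{i,k(i)}$. By symmetry $B[J,J]$ is diagonal. Thus $B$, and hence $A$, is a direct sum of non-diagonal blocks on the pairs $\{i,k(i)\}$. $\square$

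**Lemma A1 (spacing).** Fix $C>0$ and a rational $c\ne0$.

(a) Any interval of length $1/X$ in $\mathbb R/\mathbb Z$ contains $c\theta h$ for $O(X/T)$ integers $|h|\le CX$.

(b) With $\omega(t)=\min\big(1,(X\|t\|)^{-1}\big)$, we have $\sum_{|h|\le CX}\omega(\theta h)\ll XL/T$.

(c) If $B$ is a fixed nonsingular rational $s\times s$ matrix and $x,y$ range over grids, then
$$
\sum_y\Big|\sum_xF(x)e(\theta x'By)\Big|^2\ll(X^2/T)^s\,\|F\|_2^2 .
$$

*Proof.* For (a), take differences and clear the denominator of $c$. It then suffices to count the integers $k\ll X$ with $\|\theta k\|\ll1/X$. These give points in a fixed disc of the lattice
$$
\{(k/X,\;X(\theta k-m)):k,m\in\mathbb Z\}.
$$
This lattice has covolume one, and its nonzero vectors have length at least $T/X$ because $H(\theta)\ge T$. A planar lattice of covolume one with shortest vector of length $\lambda$ has $O(1+1/\lambda)$ points in a fixed disc. This proves (a), and (b) follows by summing over intervals.

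By (a), the points $c\theta h$ split into $O(X/T)$ classes that are $1/X$-separated. The large sieve inequality, applied to each class, gives (c) for $s=1$. In general $y\mapsto By$ maps a grid injectively into another grid, and we apply the case $s=1$ in each coordinate. $\square$

**Lemma A2 (Weyl sums).**

(a) For $0\le s\le6$, $\displaystyle\int_{\mathcal H_T}\mu(\theta)^s\,d\theta\ll X^{-2}\,T^{2-s/3}L$.

(b) For fixed integers $p$ and $m\ne0$, uniformly in $h_0\in\mathbb Z$ and $\alpha\in\mathbb R$,
$$
\sum_{|t|\le CX}|\chi(h_0+pt,\ \alpha+\theta mt)|^2\ll X\mu(\theta)^2 .
$$
When $p=0$, the sum is $O(X/T)$.

(c) For fixed rational $c\neq0$, $M(c\theta)^2\ll\eta+D/T$.

*Proof.* (a) Put $P(\gamma,\alpha)=\sum_xf(x)e(\gamma x^2+\alpha x)$. As a function of $\alpha$, $P^3$ has at most $3X$ frequencies, so $\sup_\alpha|P|^6\le3X\int_0^1|P|^6\,d\alpha$. The integral of $|P|^6$ over $[0,1]^2$ is at most the number of solutions in $[X]^6$ of
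$$
x_1^j+x_2^j+x_3^j=y_1^j+y_2^j+y_3^j\qquad(j=1,2).
$$
This number is $O(X^3L)$ (see Blomer & Brüdern, 2010). Hence $\int_0^1M^6\ll X^{-2}L$. Since $M$ is periodic and $\mathcal H_T$ has measure $O(T^2/X^2)$, the case $s=6$ follows. Hölder's inequality gives the rest.

(b) The case $p=0$ is Lemma A1(c). For $p\ne0$, put $\gamma=\theta m/(2p)$, $\beta=\alpha-2\gamma h_0$ and $g(x)=f(x)e(\gamma x^2)$. By Parseval's identity, the sum is at most
$$
\frac1{X^2}\sum_{h\in\mathbb Z}\Big|\sum_xg(x+h)\overline{g(x)}e(\beta x)\Big|^2\le\frac{\|\widehat g\|_\infty^2\,\|g\|_2^2}{X^2}\le XM(\gamma)^2 .
$$

(c) Squaring out gives $M(c\theta)^2\le X^{-1}\sum_{|h|<X}|\chi(h,2c\theta h)|$. The terms with $2c\theta h\notin\Xi$ contribute at most $\eta$. By Lemma A1(a) there are $O(DX/T)$ other terms. $\square$

**Lemma A3 (converting the shortfall).** With $s=\min(r-2\rho,6)$,
$$
|S(\theta)|\ll X^r\,T^{-\rho/2}\mu(\theta)^s .
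$$

*Proof.* Use Proposition 2. Write $x,y,w,z$ for the variables indexed by $I,J,R_0,R_1$, and put $m=|R_0|$.

*Step 1 (the variables in $R_1$).* Let $\widetilde Q(v)=\frac12v'(A-\Delta)v$. Since $(A-\Delta)h(z)$ is supported on $J$, the difference
$$
\phi_z(v_J)=\widetilde Q(v+h(z))-\widetilde Q(v)
$$
depends on $v$ only through $v_J$. It therefore satisfies
$$
\phi_{z+\tilde z}(y)=\phi_z(y)+\phi_{\tilde z}\big(y+h(z)_J\big).
$$
Let $d$ be a common denominator for the linear map $h$. By this identity,
$$
(\pi(z)G)(y)=e(\theta\phi_z(y))\,G\big(y+h(z)_J\big)
$$
defines a unitary representation of $\mathbb Z^{R_1}$ on $\ell^2(d^{-1}\mathbb Z^J)$.

Take $G(y)=\prod_{l\in J}f_l(y_l)$, extended by zero off $\mathbb Z^J$, and set
$$
W(z)=\prod_{l\in R_1}f_l(z_l)\,e\big(\tfrac12\theta\Delta_{ll}z_l^2\big),\qquad G^*=\sum_zW(z)\pi(z)G .
$$
The function $G^*$ is supported on a grid. By the spectral theorem for commuting unitary operators, $\sum_zW(z)\pi(z)$ has norm at most $\|\widehat W\|_\infty$. Hence
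$$
\|G^*\|_2\le X^{\rho/2}\prod_{l\in R_1}XM(\Delta_{ll}\theta/2).\tag{2}
$$

Write each point of summation in $S(\theta)$ as $(x,y,w,0)+h(z)$. Absorb the phases that involve only one of $x,y,w$ into the corresponding weight. This gives
$$
S(\theta)=\sum_{x,y,w}F(x)G^*(y)E(w)\,e\Big(\theta\big(x'A[I,J]y+x'A[I,R_0]w+w'A[R_0,J]y\big)\Big),
$$
where $\|F\|_2\le X^{\rho/2}$, $|E|\le1$, and (2) still holds.

*Step 2 (the variables in $R_0$).* By part 2 of Proposition 2, there are rational coordinates $x=(x_1,x_2)$ and $y=(y_1,y_2)$, with $x_2,y_2\in\mathbb Q^m$, in which the last phase is $\theta$ times
$$
x_1\cdot y_1+x_1'B_1w+x_2'B_2w+y_1'C_1w+y_2'C_2w,
$$
with $B_2$ and $C_2$ nonsingular. Define
$$
F_w(x_1)=\sum_{x_2}F(x)e(\theta x_2'B_2w),\qquad G_w(y_1)=\sum_{y_2}G^*(y)e(\theta y_2'C_2w).
$$
Lemma A1(c) gives $\sum_w\|F_w\|_2^2\ll(X^2/T)^m\|F\|_2^2$, and likewise for $G_w$. Apply the same lemma to $x_1\cdot y_1$ for each $w$, and then Cauchy's inequality in $w$:
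$$
|S(\theta)|\ll(X^2/T)^{(\rho-m)/2}\sum_w\|F_w\|_2\|G_w\|_2\ll(X^2/T)^{(\rho+m)/2}\|F\|_2\|G^*\|_2 .
$$
With (2), this becomes
$$
|S(\theta)|\ll X^rT^{-\rho/2}\cdot(T^{-1/2})^m\prod_{l\in R_1}M(\Delta_{ll}\theta/2).
$$
Each of the last $m+|R_1|=r-2\rho$ factors is at most $\min(1,\mu(\theta))$. $\square$

**Lemma A4 (binary blocks).** Under the first alternative of Proposition 3,
$$
\int_{\mathcal H_T}|S(\theta)|\,d\theta\ll X^6L/T .
$$

*Proof.* Here $S=S_1S_2S_3S_4$, and Lemma A1(c) gives $|S_j|\ll X^2T^{-1/2}$ on $\mathcal H_T$. By Cauchy's inequality it suffices to show that $\int_0^1|S_j|^2\ll X^2L$.

Let $A_j$ be the block and $b^{(j)}$ the corresponding part of $b$. The integral is at most the number of $z,\tilde z\in[X]^2$ with
$$
(z-\tilde z)'\big(A_j(z+\tilde z)+2b^{(j)}\big)=0 .
$$
There are $X^2$ solutions with $z=\tilde z$. Otherwise $g=A_j(z-\tilde z)$ is nonzero and determines $z-\tilde z$. Given $g$, the point $z+\tilde z$ lies on a fixed line perpendicular to $g$, which leaves $O(1+X\gcd(g_1,g_2)/|g|)$ choices. The sum of this quantity over $0<|g|\ll X$ is $O(X^2L)$. $\square$

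**Lemma A5 (three active indices).** Under the second alternative of Proposition 3,
$$
|S(\theta)|^2\ll X^{16}T^{-4}L^3\big(\eta^{1/3}+D\mu(\theta)+T^{1/2}\mu(\theta)^2\big).
$$

*Proof.* Let $V$ be the five indices outside $I_0$, and put $K=K_{I_0}$. We regard $\mathbb Z^V$ as the set of integer vectors vanishing on $I_0$.

*Step 1 (differencing).* Cauchy's inequality in the three variables indexed by $I_0$ gives
$$
|S(\theta)|^2\le X^3\sum_{x\in[X]^{I_0}}\Big|\sum_{y\in\mathbb Z^V}\prod_{l\in V}f_l(y_l)\;e\big(\theta Q(y)+\theta x'A[I_0,V]y\big)\Big|^2 .
$$
Expand the square with variables $y+h$ and $y$. Since $Q(y+h)-Q(y)=y'Ah+Q(h)$, the sums over $x$ and $y$ factorize. With $c_l(h)=|\chi(h_l,\theta(Ah)_l)|\le1$, we obtain
$$
|S(\theta)|^2\le X^{11}\sum_{h\in\mathbb Z^V\cap(-X,X)^V}\ \prod_{i\in I_0}\omega\big(\theta(Ah)_i\big)\prod_{l\in V}c_l(h).
$$

Group the $h$ by the value of $(Ah)_{I_0}\in\mathbb Z^3$. Each group $\Gamma$ is the part of a coset of the rank-two lattice $K\cap\mathbb Z^V$ that lies in the box. By Lemma A1(b), the weights of the groups have sum $O((XL/T)^3)$. It therefore suffices to prove, for every $\Gamma$, that
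$$
Y:=\sum_{h\in\Gamma}\prod_{l\in V}c_l(h)\ll\frac{X^2}T\big(\eta^{1/3}+D\mu+T^{1/2}\mu^2\big).\tag{3}
$$

If $j$ is full, then $h\mapsto(h_j,(Ah)_j)$ is injective on $\Gamma$. The case $p=0$ of Lemma A2(b) gives
$$
\sum_{h\in\Gamma}c_j(h)^2\le\sum_{|h_j|<X}\ \sum_{m\ll X}|\chi(h_j,\theta m)|^2\ll X^2/T.\tag{4}
$$

*Step 2 (coordinates on the plane).* Choose an active index $k$, taking one that is not full if there is one. Choose a basis $v,\tilde v$ of $K\cap\mathbb Z^V$ with $(Av)_k=0$ and $(A\tilde v)_k\neq0$. Since $A$ is nonsingular, some $l\in V\setminus\{k\}$ has $(Av)_l\ne0$. These choices depend only on $A$.

Fix $h_0\in\Gamma$ and write $h=h_0+tv+\tilde t\tilde v$, with $t,\tilde t\ll X$. For each $\tilde t$, Lemma A2(b) gives
$$
\sum_tc_l(h)^2\ll X\mu^2 .\tag{5}
$$

*Step 3 (an active index that is not full).* Suppose $k$ is not full. Then $h_k$ is a multiple of $(Ah)_k$ on $K$, so $v_k=0$ and $c_k(h)$ depends only on $\tilde t$. Lemma A2(b) gives $\sum_{\tilde t}c_k^2\ll X\mu^2$. Together with (5), this yields $\sum_\Gamma c_k^2c_l^2\ll X^2\mu^4$.

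There are at least two full indices, so we may choose a full index $j\ne l$. Necessarily $j\ne k$. By (4),
$$
Y\le\Big(\sum_\Gamma c_j^2\Big)^{1/2}\Big(\sum_\Gamma c_k^2c_l^2\Big)^{1/2}\ll X^2T^{-1/2}\mu^2,
$$
which proves (3) in this case.

*Step 4 (three full indices).* Otherwise every active index is full, and there are distinct full indices $i,j,k$. Let $\Gamma_0$ consist of the $h\in\Gamma$ with $\theta(Ah)_k\notin\Xi$. Arguing as for (4) and using uniformity,
$$
\sum_{\Gamma_0}c_k^3\le\sum_{h_k}\ \sup_{\xi\notin\Xi}|\chi(h_k,\xi)|\sum_{m\ll X}|\chi(h_k,\theta m)|^2\ll\eta X^2/T .
$$
Since $c_i,c_j\le1$, Hölder's inequality and (4) give $\sum_{\Gamma_0}c_ic_jc_k\ll\eta^{1/3}X^2/T$.

On $\Gamma\setminus\Gamma_0$ we have $\theta(Ah_0)_k+\theta(A\tilde v)_k\tilde t\in\Xi$. By Lemma A1(a), this allows $O(DX/T)$ values of $\tilde t$. For each of them, (5) and Cauchy's inequality give $\sum_tc_l\ll X\mu$. These terms contribute $O(D\mu X^2/T)$ to $Y$, and (3) follows. $\square$

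**Proof of Theorem 2.** We take the tiers in order.

*Tier I.* Here $|S|\le X^r\prod_lM(A_{ll}\theta/2)$, with $r\ge8$ factors. Bound two factors by Lemma A2(c), six by $\mu$, and the rest by $1$. Lemma A2(a) gives $\int_{\mathcal H_T}|S|\ll X^{r-2}L(\eta+D/T)$.

*Tier II.* Lemmas A3 and A2(a) give
$$
\int_{\mathcal H_T}|S|\ll X^{r-2}L\,T^{2-\rho/2-s/3},\qquad s=\min(r-2\rho,6).
$$
If $s=6$, then $\rho/2+s/3\ge5/2$. Otherwise $\rho/2+s/3=r/3-\rho/6$. This is at least $13/6$ when $r=8$ and $\rho\le3$, and at least $r/4\ge9/4$ when $r\ge9$. So the integral is $O(X^{r-2}LT^{-1/6})$.

*Tier III.* Lemma A4 covers the first alternative of Proposition 3. For the second, take square roots in Lemma A5 and apply Lemma A2(a) with $s=0,\frac12,1$:
$$
\int_{\mathcal H_T}|S|\ll X^6L^{5/2}\big(\eta^{1/6}+D^{1/2}T^{-1/6}+T^{-1/12}\big).
$$

Each of these bounds implies the one claimed. $\square$

## Appendix B: The prime weight and the major arcs

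For a finitely supported real function $g$ on $\mathbb Z$, put
$$
\|g\|_{U^3}^8=\sum_{x\in\mathbb Z,\;h\in\mathbb Z^3}\ \prod_{\epsilon\in\{0,1\}^3}g(x+\epsilon\cdot h).
$$
Let $\Pi$ be the product of the primes up to $Z=\exp(L^{1/10})$, and set
$$
\Lambda^\sharp(x)=\frac{\Pi}{\varphi(\Pi)}\mathbf 1_{\gcd(x,\Pi)=1}.
$$
With $\Lambda$ the von Mangoldt function, the theorem of Leng (2022) states that
$$
\big\|(\Lambda-\Lambda^\sharp)\mathbf 1_{[X]}\big\|_{U^3}^8\ll_aX^4L^{-a}\qquad\text{for every }a>0.\tag{6}
$$

**Proof of Proposition 1.** Since $a$ is arbitrary, constant factors may be ignored. Including the prime powers changes $\chi$ by $O(X^{-1/2})$, so we may take $f=\Lambda\mathbf 1_{[X]}/L$. Write $f=f^\sharp+f^\flat$ with $f^\sharp=\Lambda^\sharp\mathbf 1_{[X]}/L$. By Mertens' theorem, both parts are bounded by $1$ for large $X$. This splits $\chi$ into four terms.

*Step 1 (terms containing $f^\flat$).* Let $g_1,g_2\in\{f^\sharp,f^\flat\}$, not both equal to $f^\sharp$, and put $F_h(x)=g_1(x+h)g_2(x)$. The function $\widehat F_h^{\,2}$ has at most $2X$ frequencies, so $\|\widehat F_h\|_\infty^4\le2X\int_0^1|\widehat F_h|^4$. The sum of these integrals over $h$ is a Gowers inner product of four copies of $g_1$ and four of $g_2$. The Gowers–Cauchy–Schwarz inequality (Gowers, 2001) and (6) give
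$$
\sum_h\|\widehat F_h\|_\infty^4\le2X\,\|g_1\|_{U^3}^4\|g_2\|_{U^3}^4\ll X^5L^{-4a}.
$$
By Hölder's inequality, $\sum_hX^{-1}\|\widehat F_h\|_\infty\ll XL^{-a}$.

*Step 2 (the sieve term).* The remaining term is at most $|\Sigma|/X$, where $\Sigma$ is the sum of $e(\xi x)$ over those $x$ in a subinterval of $[X]$ with $\gcd(x(x+h),\Pi)=1$.

Let $k=\lceil(a+e^2)\log L\rceil$, and truncate inclusion–exclusion at the divisors of $\Pi$ with at most $k$ prime factors. For large $X$ we have $Z^{k+1}\le X^{1/4}$ and $\sum_{p\le Z}2/p\le\log L$. If $d\mid\Pi$ has $j$ prime factors, then $d\mid x(x+h)$ defines at most $2^j$ residue classes modulo $d$. By the Bonferroni inequalities, the truncation error is at most
$$
\frac{2X(\log L)^{k+1}}{(k+1)!}\le2Xe^{-k}\le2XL^{-a}.
$$
Summing geometric series therefore gives
$$
\Sigma\ll XL^{-a}+2^k\sum_{d\le X^{1/4}}\min\big(X/d,\ \|d\xi\|^{-1}\big).
$$

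Let $E=2^kL^{a+1}$, which is at most a fixed power of $L$. Let $\Xi$ consist of the points within $E/X$ of a fraction with denominator at most $E$. It is covered by $O(E^3)$ intervals of length $1/X$.

If $\xi\notin\Xi$, Dirichlet's theorem gives a reduced fraction $u/q$ with $E<q\le X/E$ and $|\xi-u/q|\le q^{-2}$. The sum over $d$ is then $O\big((X/q+X^{1/4}+q)L\big)$ (Vaughan, 1997, Lemma 2.2). Hence $\Sigma\ll XL^{-a}$ uniformly in $h$, as required. $\square$

**Lemma B1 (local decay).** If $r\ge8$, then $C(q,u)\ll q^{-3}$ for $\gcd(u,q)=1$, and $\mathcal I(\beta)\ll(1+|\beta|)^{-3}$.

*Proof.* As in Appendix A, fix $n-r$ variables. We may then assume that $A$ is nonsingular of order $r$, provided we allow an arbitrary linear term.

The indicator of the units modulo $q$ is a combination of additive characters whose coefficients have total absolute value $O_\varepsilon(q^\varepsilon)$. For any integer vector $b$, differencing gives
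$$
\Big|\sum_{z\bmod q}e\Big(\frac{uQ(z)+b\cdot z}q\Big)\Big|^2\le q^r\,\#\{h\bmod q:Ah\equiv0\}\ll q^r .
$$
Thus $C(q,u)\ll_\varepsilon q^{-r/2+\varepsilon}$.

For $|\beta|\ge2$, put $\delta=|\beta|^{-r}$. In each variable replace $\mathbf 1_{[0,1]}$ by $\psi=\mathbf 1_{[0,1]}*\delta^{-1}\mathbf 1_{[0,\delta]}$. This changes the integral by $O(\delta)$, and $\|\widehat\psi\|_1\ll\log|\beta|$. By the Fresnel formula, the smoothed integral has absolute value at most $|\det(\beta A)|^{-1/2}\|\widehat\psi\|_1^r\ll|\beta|^{-r/2}(\log|\beta|)^r$. $\square$

**Proof of Theorem 1.** Lemma B1 gives absolute convergence. With $f$ as in Proposition 1,
$$
\mathcal R(N;X)=L^n\int_0^1S_f(\theta)e(-\theta N)\,d\theta .
$$
Choose $b$ so that $f$ is $(L^{-6(a+n+4)},L^b)$-uniform for large $X$, and put $P=L^{12(a+b+n+4)}$. The major arcs are the intervals $|\theta-u/q|\le P/X^2$ in $\mathbb R/\mathbb Z$, where $q\le P$ and $\gcd(u,q)=1$. They are disjoint for large $X$.

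Every other $\theta$ has height at least $P$. The minor arcs are therefore covered by $O(L)$ sets $\mathcal H_T$ with $P\le T\le X$. By Theorem 2 they contribute
$$
\ll X^{n-2}L^{n+4}\big(L^{-(a+n+4)}+L^bP^{-1/12}\big)\ll X^{n-2}L^{-a}.
$$

On a major arc, write $\theta=u/q+\beta/X^2$ and split each variable into residue classes modulo $q$. The function $e(\beta Q(z/X))$ has variation $O(P)$ in each variable. The Siegel–Walfisz theorem and partial summation, applied to one variable at a time, give for every fixed $a'>0$
$$
L^nS_f(\theta)=X^nC(q,u)\,\mathcal I(\beta)+O\big(X^nL^{-a'}\big).
$$
The major arcs have measure $O(P^3/X^2)$, so the error is acceptable once $a'$ is large. Integrating the main term gives $X^{n-2}$ times the product of the singular series and singular integral, truncated to $q\le P$ and $|\beta|\le P$. By Lemma B1, completing both costs $O(X^{n-2}/P)$, uniformly in $N$. $\square$

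**Proof of Corollary 1.** The singular series is the Euler product $\mathfrak S(N)=\prod_p\sigma_p$, where
$$
\sigma_p=\lim_{k\to\infty}\frac{p^k}{\varphi(p^k)^n}\,\#\big\{z\in((\mathbb Z/p^k\mathbb Z)^\times)^n:Q(z)\equiv N\big\}.
$$
Lemma B1 gives $\sigma_p=1+O(p^{-2})$ uniformly in $N$. At a solution in $p$-adic units, some coordinate of the gradient $Az$ has valuation at most $v=v_p(\det A)$. Hensel's lemma then gives $\sigma_p\ge p^{-(2v+1)(n-1)}$. Hence $\mathfrak S(N)\gg1$ for all admissible $N$.

By Fourier inversion, $\mathfrak J$ is the continuous density of $Q(z)$ for $z$ uniform on $[0,1]^n$. The gradient of $Q$ does not vanish on $(0,1)^n$, so $\mathfrak J$ is positive at every value that $Q$ takes there.

In part 1, homogeneity gives $\mathfrak J(0)>0$, and Theorem 1 shows that $\mathcal R(N;X)\to\infty$ as $X\to\infty$. In part 2, $\mathfrak J\gg1$ on some interval $[t/2,t]$ with $t>0$. For large $N$, choose an integer $X$ with $N/X^2$ in this interval. Theorem 1 then gives $\mathcal R(N;X)>0$. $\square$
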